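\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Pro}[equation]{Proposition}
\newtheorem{Def}[equation]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\LL}{\operatorname{ll}}
\newcommand{\Length}{\operatorname{Length}}

\begin{document}

\title[Blow-up sets of embedded minimal disks]
{The curvature blow-up sets of embedded minimal disks in $\RR^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
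\maketitle

\setcounter{section}{-1}
\section{Introduction}

This paper determines, locally, which sets are the singular set of a sequence of embedded minimal disks in a ball in $\RR^3$. When the radii of the balls go to infinity, the lamination theorem of Colding and Minicozzi, theorem 0.1 of \cite{CM4}, says that the curvature blows up along a Lipschitz curve. In a fixed ball the singular set can have gaps. White \cite{W} proved that it is locally contained in a $C^1$ curve. He asked whether $C^1$ can be replaced by $C^{1,1}$, and which subsets of such curves occur. We answer both questions. The answer to the first is no, but only by a factor of $\log\log$.

A \emph{disk in} an open set $U\subset\RR^3$ will mean a connected, simply connected minimal surface that is properly embedded in $U$. A set $K\subset U$ is the \emph{blow-up set} of a sequence $\Sigma_n$ of disks in $U$ if $\sup_{B_r(p)\cap\Sigma_n}|A|\to\infty$ for all $p\in K$ and $r>0$, while the curvatures are uniformly bounded near each point of $U\setminus K$. Every sequence has a subsequence with a blow-up set; see section I.1 of \cite{CM4}. Set $\LL(t)=\log\log(16+t)$.

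\begin{Def}
A set $K\subset\RR^3$ is \emph{$(M,R)$-admissible} if there are unit vectors $\nu(p)$, $p\in K$, so that for all distinct $p,q\in K$
\begin{align}
|\nu(p)\times\nu(q)|&\le M\,\frac{|p-q|}{R}\,,\label{e:adm1}\\
|(q-p)\times\nu(p)|&\le M\,\frac{|p-q|^2}{R}\,\LL\Big(\frac{R}{|p-q|}\Big)\,.\label{e:adm2}
\end{align}
\end{Def}

The two main theorems are converse to each other.

\begin{Thm}\label{t:nec}
There exists $C$ so that if $K$ is the blow-up set of a sequence of disks in $B_{2R}$, then $K\cap B_R$ is $(C,R)$-admissible.
\end{Thm}

\begin{Thm}\label{t:suf}
There exists $C>1$ so that if $K\subset B_R$ is relatively closed and $(1,R)$-admissible and $0\in K$, then $K\cap B_{R/C}$ is the blow-up set of a sequence of disks in $B_{R/C}$.
\end{Thm}

We say that $K$ is a \emph{blow-up set near} $p\in K$ if, for some $r>0$, $K\cap B_r(p)$ is the blow-up set of a sequence of disks in $B_r(p)$.

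\begin{Cor}\label{c:main}
Let $K$ be relatively closed in an open subset of $\RR^3$ and let $p\in K$.
\begin{enumerate}
\item $K$ is a blow-up set near $p$ if and only if some neighborhood of $p$ in $K$ is $(M,R)$-admissible for some $M$ and $R$.
\item In that case a neighborhood of $p$ in $K$ lies on a $C^1$ curve whose unit tangent has modulus of continuity $O(t\log\log(1/t))$. In particular, the curve is $C^{1,\alpha}$ for all $\alpha<1$.
\item This modulus is optimal. The set
\begin{equation}\label{e:example}
\{0\}\cup\{(t^2\log\log(1/t),\,0,\,t)\mid t=2^{-k},\ k\ge10\}
\end{equation}
is a blow-up set near $0$. No neighborhood of $0$ in it lies on a curve whose unit tangent has modulus $o(t\log\log(1/t))$, and so none lies on a $C^{1,1}$ curve.
\item Every closed subset of an embedded $C^{1,1}$ curve is a blow-up set near each of its points.
\end{enumerate}
\end{Cor}

The model is a sequence of helicoids whose pitch goes to zero. There $K$ is the axis, the limit leaves are the planes orthogonal to it, and $\nu$ is their normal. In general $\nu$ is again the normal to the limit leaves, and \eqref{e:adm2} measures how far $K$ can be from orthogonal to them.

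Meeks \cite{Me} used the uniqueness of the helicoid \cite{MR} to show that a singular set which is a curve is $C^{1,1}$, and that the curve in the lamination theorem is a line. White's theorem comes from this by a blow up argument, which gives no modulus of continuity. Theorem \ref{t:nec} contains these regularity results: along an arc in $K$ the tangent is $\nu$, which is Lipschitz, and letting $R\to\infty$ forces any three points of $K$ to be collinear. Our proof uses the lamination theorem, but not \cite{Me}, \cite{MR} or \cite{W}.

In the other direction, Meeks and Weber \cite{MW} realized every $C^{1,1}$ curve as a singular set. Hoffman and White \cite{HW1}, and then Kleene \cite{Kl}, realized every closed subset of a line, after special cases in \cite{CM6}, \cite{De}, \cite{Kh}. The local versions of these results are contained in (4). Our results are local and Euclidean; we do not treat other ambient metrics.

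Here is how the two theorems are proven. Take $R$ of order one and let $p,q\in K$ be a small distance $d$ apart. Between the leaves through $p$ and $q$, each disk contains a multi-valued graph over an annulus of conformal width about $\log(1/d)$. We write the horizontal part of $q-p$ in terms of integrals of holomorphic one-forms, and push the contour out to a spiral of radius one. The integrand is then of size $d^2$, but there is no bound for the number of turns. The cancellation that is needed comes from pairing positive with negative Fourier modes on each turn and summing over the turns by Young's inequality \cite{Y}. All the modes but one give $O(d^2)$. The remaining mode is the vertical flux. It is conjugate to the height, and conjugation across a strip of width $\log(1/d)$ costs a factor of $\log\log(1/d)$. Complex analysis was used to study these multi-valued graphs in \cite{CM7} and \cite{BB}.

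For Theorem \ref{t:suf} we construct a building block that crosses one gap of $K$ and in which this loss does occur; see Lemma \ref{l:block}. The blocks are then stacked. As in \cite{MW}, the surfaces solve a Bj\"orling problem with a rapidly spinning normal. Adding up rational data, one term for each piece of $K$, goes back to \cite{CM6} and \cite{De}. We prove embeddedness by showing that changing the phase of the spin foliates the complement of the axis. For a straight axis this is the $\theta$-graph property of \cite{HW2}.

We write points of $\RR^3$ as $(z,x_3)$ with $z=x_1+ix_2$. Balls in $\RR^3$ are $B_r(x)$, disks in $\CC$ are $D_r(z)$, and the center is omitted when it is $0$. The second fundamental form is $A$, the unit normal is $\nn$, and $C$ is an absolute constant that may change from line to line. A \emph{sheet} is a piece of a surface that is a graph over a domain in $\CC$. Two sheets of an embedded surface over the same connected domain are equal or disjoint. We use freely the interior estimates and Harnack inequality for minimal graphs and their differences, Rad\'o's theorem, and the fact that a disk meets a smaller ball in a union of disks; see \cite{CM1}.

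\renewcommand{\thepart}{\Roman{part}}
\numberwithin{section}{part}

\part{Limit leaves and the conjugate surface}

\section{Chord arc bounds and limit leaves}

We need four results of Colding and Minicozzi. They are stated there for compact disks with boundary in a sphere; our disks are of this form after a slight change of radius.

\smallskip\noindent
(A) (Theorem 0.1 of \cite{CM4} and its proof.) Let $\Sigma_n$ be disks in $B_{R_n}$ with $R_n\to\infty$ and $\sup_{B_1\cap\Sigma_n}|A|\to\infty$. After passing to a subsequence and rotating, the blow-up set is a Lipschitz curve $\cS$ that meets each horizontal plane once. Away from $\cS$ the disks converge to the foliation by horizontal planes.

\smallskip\noindent
(B) (Theorem 5.8 of \cite{CM3}; see also the introduction of \cite{CM4}.) There exists $C$ with the following property. Let $\Sigma_n$ be disks in $B_R$ whose curvatures blow up at $0$. After passing to a subsequence and rotating, they contain $2$-valued graphs over $D_{R/C}\setminus D_{r_n}$, $r_n\to0$, that converge away from $0$ to a minimal graph over $D_{R/C}$ through $0$.

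\smallskip\noindent
(C) (Corollary 0.4 of \cite{CM4}.) There exist $C>1$ and $\epsilon_0\in(0,1)$ with the following property. If $\Sigma_1,\Sigma_2$ are disjoint disks in $B_{Cr}$ that both meet $B_{\epsilon_0r}$, then $|A|\le1/r$ on each component of $\Sigma_1\cap B_r$ that meets $B_{\epsilon_0r}$.

\smallskip\noindent
(D) (Proposition 1.1 of \cite{CM5}.) There exists $C$ with the following property. If the intrinsic ball of radius $Cr$ about a point $x$ of an embedded minimal disk $\Sigma$ does not reach the boundary, then it contains the component of $\Sigma\cap B_r(x)$ through $x$.

\smallskip
Define the curvature scale of $\Sigma$ at $x\in\RR^3$ by
\[
s(x)=\sup\{r\mid |A|\le1/r\text{ on }\Sigma\cap B_r(x)\}\,.
\]
The next lemma is a form of the chord arc bound of \cite{CM5}.

\begin{Lem}\label{l:ca}
There exists $C_a$ so that if $r>s(x)$ and $\Sigma$ is a disk in an open set containing $B_{C_ar}(x)$, then any two points of $\Sigma\cap B_r(x)$ are joined by a path in $\Sigma$ of length at most $C_ar$.
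\end{Lem}

\begin{proof}
There is a point $y\in\Sigma\cap B_r(x)$ with $|A|(y)>1/r$. By (C), only one component of $\Sigma\cap B_{Cr/\epsilon_0}(x)$ can meet $B_r(x)$. Now apply (D) at $y$.
\end{proof}

\begin{Lem}\label{l:leaf}
There exist $\epsilon_1,\epsilon_2\in(0,1/100)$ and $C$ so that the following holds. Let $\Sigma_n$ be disks in $B_{2R}$ whose curvatures blow up at $p\in B_R$. Pass to a suitable subsequence. Then there is a minimal surface $\cL_p\ni p$ so that, in coordinates where $p=0$ and $T_p\cL_p$ is horizontal:
\begin{enumerate}
\item[(a)] $\cL_p$ is the graph of $u_p$ over $D_{\epsilon_2R}$, with $|\nabla u_p|\le\epsilon_1/2$ and $|\nabla^2u_p|\le C/R$. Each point of $\cL_p\setminus\{p\}$ is a limit of points of $\Sigma_n$.
\item[(b)] For each $r>0$ and all large $n$, every point $(z,x_3)\in\Sigma_n$ with $r\le|z|\le\epsilon_2R$ and $|x_3|\le\epsilon_1|z|$ lies on a sheet over $D_{\epsilon_1|z|}(z)$ with gradient at most $1$.
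\item[(c)] If $x_n\in\Sigma_n$ converge to $x\in\cL_p\setminus\{p\}$, then the sheets through $x_n$ continue along any path in $\cL_p\setminus\{p\}$ from $x$, and converge smoothly to $\cL_p$ along it.
\end{enumerate}
\end{Lem}

\begin{proof}
Apply (B) to the components of $\Sigma_n\cap B_{R/2}(p)$ that contain the points of large curvature. The curvature estimate for minimal graphs gives (a) once $\epsilon_2/\epsilon_1$ is small.

Let $x=(z,x_3)$ be as in (b). A sheet $S$ of the $2$-valued graph is $C^2$ close to the limit graph over $D_{|z|/2}(z)$, and it passes within $2\epsilon_1|z|$ of $x$. If $x\in S$ we are done. Otherwise (C) gives $|A|\le C/|z|$ on the component of $\Sigma_n\cap B_{|z|/C}(x)$ through $x$. This component is disjoint from $S$, so its tangent plane at $x$ has slope at most $C\sqrt{\epsilon_1}$. This gives (b) for $\epsilon_1$ small. Finally, (c) follows from (b) and the Harnack inequality for the difference with $S$.
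\end{proof}

\section{A H\"older estimate across the axis}

An oriented disk $\Sigma$ is a simply connected Riemann surface on which the coordinate functions are harmonic. Define a holomorphic map $\Psi=(\alpha,\beta,h):\Sigma\to\CC^3$, up to a constant, by
\[
d\alpha=\partial z\,,\qquad d\beta=-\partial\bar z\,,\qquad dh=\partial x_3\,.
\]
It records both $\Sigma$ and its conjugate surface. We have $|d\Psi|\le C$ and
\begin{equation}\label{e:null}
dz=d\alpha-d\bar\beta\,,\qquad dx_3=2\re dh\,,\qquad d\alpha\,d\beta=dh^2\,.
\end{equation}
Reversing the orientation replaces $\beta$ by $-\bar\alpha$. On the graph of a function $u$, oriented so that the projection to $\CC$ preserves orientation,
\begin{equation}\label{e:gauss}
dh=g\,d\alpha\,,\qquad d\beta=g^2\,d\alpha\,,\qquad\text{where }\ g=\frac{2u_z}{1+\sqrt{1+|\nabla u|^2}}\,.
\end{equation}
In particular, on a sheet with a given orientation, $d\Psi$ is a smooth function of $\nabla u$ applied to $dz$.

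We will show that $\Psi$ takes nearby values at nearby points with the same orientation, even if they lie on different sheets. For two paths $\mu,\mu':[0,1]\to\Sigma$, set
\[
\mathcal E(\mu,\mu')=\int_0^1\Big|\frac{d}{dt}\big(\Psi\circ\mu-\Psi\circ\mu'\big)\Big|\,dt\,.
\]
A rotation of $\RR^3$ changes $\mathcal E$ by at most a bounded factor. The next lemma is a version of the sublinear growth of the separation from \cite{CM2}.

\begin{Lem}\label{l:step}
There exists $\Gamma>2$ so that the following holds. Let $x\in\Sigma$ and $s=s(x)$, where $\Sigma$ is an oriented disk in an open set containing $B_{\Gamma s}(x)$. Suppose that $x'\in\Sigma$, $\delta=|x-x'|\le s/\Gamma$ and $\nn(x)\cdot\nn(x')>0$. Then there are paths $\mu$ from $x$ to a point $y$, and $\mu'$ from $x'$ to a point $y'$, with $\Length(\mu)\le\Gamma s$ and $\mathcal E(\mu,\mu')\le\Gamma\delta$, so that either $y=y'$ or
\[
s(y)\le s/16\,,\qquad|y-y'|\le2\delta\,,\qquad\nn(y)\cdot\nn(y')>0\,.
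\]
\end{Lem}

\begin{proof}
Suppose that this fails for a sequence with $\Gamma_n\to\infty$. Normalize so that $x=0$, $s=1$ and $T_0\Sigma_n$ is horizontal. Then $\delta_n\to0$ and $|A|\le1$ in $B_1$. Hence $0$ and $x_n'$ lie on sheets over a fixed disk, and the tangent planes at $x_n'$ converge to the horizontal. Keeping $\mu$ constant, let $\mu'$ first move $x_n'$ in its sheet to the point over $0$. This contributes at most $C\delta_n$ to $\mathcal E$. If the two sheets are equal, we are done. Otherwise their difference $w_n$ has a sign, and $|w_n(0)|\le(1+o(1))\,\delta_n$.

Suppose first that the curvatures are uniformly bounded on each compact set. Then a subsequence of the pointed surfaces $(\Sigma_n,0)$ converges to a complete minimal surface. It is not flat, since by Lemma \ref{l:ca} a point with $|A|>1/2$ lies at bounded intrinsic distance from $0$. By the Harnack inequality, the second sheet continues as a normal graph over the first along any path of bounded length. The normalized separations converge to a positive Jacobi field on the universal cover of the limit. The universal cover is therefore stable, and so it is flat by \cite{FS}. This is a contradiction.

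Thus the curvatures blow up somewhere along a subsequence. By Lemma \ref{l:ca}, one component of $\Sigma_n\cap B_{\Gamma_n/2}$ contains $\Sigma_n\cap B_{\Gamma_n/C}$, and we apply (A) to it. Both sheets converge to the horizontal plane through $0$, along any path that avoids the single point $e$ where this plane meets $\cS$. Note that $|e|\ge1$. By the Harnack inequality, $w_n/w_n(0)$ subconverges smoothly to a positive harmonic function on the universal cover of $\CC\setminus\{e\}$. This cover is conformally $\CC$, so the limit is $1$.

Continue $\mu$ and $\mu'$ by the lifts to the two sheets of the segment from $0$ towards $e$, stopping at distance $1/100$ from $e$. Along this segment $|\nabla w_n|=o(\delta_n)$ and $|w_n|\le(1+o(1))\,\delta_n$. The two sheets have the same orientation, so the lifts contribute $o(\delta_n)$ to $\mathcal E$. The curvatures blow up at $e$, so $s(y)\le1/16$ for large $n$. The conclusion therefore holds for large $n$, which is a contradiction.
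\end{proof}

\begin{Pro}\label{p:holder}
There exists $C$ so that the following holds. Let $x\in\Sigma$ and $r>s(x)$, where $\Sigma$ is an oriented disk in an open set containing $B_{Cr}(x)$. Suppose that $x'\in\Sigma$, $\delta=|x-x'|\le r$ and $\nn(x)\cdot\nn(x')>0$. Then
\begin{equation}\label{e:holder1}
|\Psi(x)-\Psi(x')|\le C\,r^{1/4}\delta^{3/4}\,.
\end{equation}
If also $|\alpha(x)|\le r$, then for all integers $m\ge0$
\begin{equation}\label{e:holder2}
\Big|\int_x^{x'}\alpha^m\,dh\Big|\le C\,(m+1)\,(Cr)^m\,r^{1/4}\delta^{3/4}\,.
\end{equation}
\end{Pro}

\begin{proof}
Starting with $y_0=x$ and $y_0'=x'$, apply Lemma \ref{l:step} repeatedly to get pairs $y_j,y_j'$ at distance $\delta_j$. Stop at the first $J$ with $y_J=y_J'$ or $\delta_J>s(y_J)/\Gamma$. We have $s(y_j)\le16^{-j}r$ until the process stops, so all the paths $\mu$ together have length at most $2\Gamma r$. The process does stop, since $s$ has a positive lower bound on compact sets. For $j<J$,
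\[
\delta_j\le\min\{2^j\delta,\,16^{-j}r\}\le2^{-j/4}\,r^{1/4}\delta^{3/4}\,,
\]
and $\delta_J\le2\delta_{J-1}$ if $J\ge1$. By Lemma \ref{l:ca}, $y_J'$ is joined to $y_J$ by a path of length at most $C\delta_J$. Concatenating, we get paths $\mu$ from $x$ and $\mu'$ from $x'$ with a common endpoint and with
\[
\Length(\mu)\le Cr\,,\qquad\mathcal E:=\mathcal E(\mu,\mu')\le C\sum_{j\le J}\delta_j\le C\,r^{1/4}\delta^{3/4}\,.
\]
Integrating back from the endpoint gives $|\Psi\circ\mu-\Psi\circ\mu'|\le\mathcal E$ at all times, which includes \eqref{e:holder1}. If $|\alpha(x)|\le r$, then $|\alpha|\le Cr$ on both paths. The integrals of $\alpha^m\,dh$ over $\mu$ and $\mu'$ then differ by at most $(Cr)^m\,\mathcal E+m\,(Cr)^{m-1}\,\mathcal E\cdot Cr$. This gives \eqref{e:holder2}.
\end{proof}

\part{The proof of Theorem \ref{t:nec}}

Choose a countable dense subset of $K\cap B_R$. By a diagonal argument, we may assume that Lemma \ref{l:leaf} holds at each of its points $p$. Let $\nu(p)$ be a unit normal to $\cL_p$ at $p$. It suffices to prove \eqref{e:adm1} and \eqref{e:adm2} on this subset, since the line field $\pm\nu$ then extends by continuity.

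Scale so that $R$ is a large absolute constant. Fix two points $p,q$ of the subset and set $d=|p-q|$. We may assume that $d$ is smaller than any given absolute constant, since otherwise both inequalities are trivial. Choose coordinates so that $p=0$ and $\nu(p)=(0,0,1)$. We must show that
\begin{equation}\label{e:goal}
|\nu(p)\times\nu(q)|\le Cd\qquad\text{and}\qquad|z(q)|\le Cd^2\log\log(1/d)\,.
\end{equation}
In this part $d$ is fixed and $n$ is large depending on $d$. We pass to subsequences freely.

\section{The spiral between two leaves}

The leaves $\cL_p$ and $\cL_q$ are disjoint in $B_{\epsilon_2R/2}$. Indeed, two minimal surfaces that meet do so along curves, so they would meet at a point other than $p$ and $q$. By Lemma \ref{l:leaf}(c) they would agree near that point. By unique continuation $q$ would lie on $\cL_p\setminus\{p\}$, where the curvatures are bounded by Lemma \ref{l:leaf}(b).

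Two disjoint surfaces with bounded curvature are nearly parallel where they are close. Hence $\cL_q$ contains the graph of a function $u_q$ over $D_{20}$, through $q$. After a reflection $u_q>u_p$, and the Harnack inequality gives
\begin{equation}\label{e:leaves}
\|u_q-u_p\|_{C^2(D_{15})}\le Cd\,.
\end{equation}
This proves the first inequality in \eqref{e:goal}.

Translating $\Sigma_n$ by vectors that go to zero, we may assume that $0\in\Sigma_n$. Orient each $\Sigma_n$ in either way and normalize $\Psi(0)=0$, so that $z=\alpha-\bar\beta$. By Lemma \ref{l:ca}, for each fixed $r\in(0,3]$ and large $n$,
\begin{equation}\label{e:core}
|\Psi|\le Cr\quad\text{on }\Sigma_n\cap B_r\,.
\end{equation}
Choose $q_n\in\Sigma_n$ with $q_n\to q$. The rest of this part proves the following estimate.

\begin{Pro}\label{p:beta}
For either choice of orientations, $|\beta(q_n)|\le Cd^2\log\log(1/d)$ along a subsequence.
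\end{Pro}

Applying this to both orientations bounds both $\alpha(q_n)$ and $\beta(q_n)$. Since $z=\alpha-\bar\beta$, this gives \eqref{e:goal} and Theorem \ref{t:nec}. Note that the proposition is unchanged if we reflect in a vertical plane and reverse the complex structure, since this only conjugates $\beta$.

Let $(\rho,\theta)$ be polar coordinates on the universal cover of $\CC\setminus\{0\}$, and set $k_1=\lceil\log(1/d)\rceil$ and $k_0=k_1+4$. By \eqref{e:leaves}, if $C_0$ is a large constant, then Lemma \ref{l:leaf}(b) applies throughout the region
\begin{equation}\label{e:region}
\{\,C_0d\le|z|\le10,\ \ u_p-d\le x_3\le u_q+d\,\}\,.
\end{equation}

\begin{Lem}\label{l:spiral}
After possibly reflecting in a vertical plane, $\Sigma_n$ contains the multi-valued graph of a function $u(\rho,\theta)$ on $C_0d\le\rho\le10$, $-2\pi k_0\le\theta\le2\pi(N+k_0)$, where $N=N_n\ge1$, so that:
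\begin{enumerate}
\item The projection of the graph to $\CC$ preserves orientation.
\item $u(\rho,\theta+2\pi)>u(\rho,\theta)$.
\item On $|\theta|\le2\pi k_0$, we have $u(\rho,\theta)\to u_p$ and $u(\rho,\theta+2\pi N)\to u_q$ smoothly as $n\to\infty$.
\end{enumerate}
\end{Lem}

\begin{proof}
Lemma \ref{l:leaf}(c) gives multi-valued graphs $u$ and $u^+$ over the annulus that converge to $u_p$ and $u_q$ on every bounded range of $\theta$.

No such $u$ closes up after one turn. If it did, its outer boundary would bound a disk in $\Sigma_n$, and by Rad\'o's theorem this disk would be a graph over $D_{10}$. The graph passes within $Cd$ of $0$, so by Lemma \ref{l:ca} it contains $\Sigma_n\cap B_{Cd}$. This contradicts the curvature estimate for graphs, since the curvatures blow up at $0$.

Since $\Sigma_n$ separates the ball, consecutive sheets on a vertical line have opposite orientations. Thus there is a sheet of the other orientation between $u(1,0)$ and $u(1,2\pi)$, and it also converges to $\cL_p$. We can therefore arrange (1). By embeddedness $u(\rho,\theta+2\pi)-u(\rho,\theta)$ has a sign, and a reflection gives (2).

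As long as $u(1,2\pi k)<u^+(1,0)$, we can continue $u$ through the turn $2\pi k\le\theta\le2\pi(k+1)$. This is because it is trapped between $u(\rho,\theta-2\pi)$ and $u^+(\rho,\theta-2\pi k)$, and so stays in \eqref{e:region}. Since $\Sigma_n$ is proper, there is a first $N$ with $u(1,2\pi N)\ge u^+(1,0)$. The trapping gives $u(1,2\pi N)<u^+(1,2\pi)$. Hence $u(1,2\pi N)\to u_q(1)$, and Lemma \ref{l:leaf}(c) gives the remaining turns and (3).
\end{proof}

By (2), (3) and \eqref{e:leaves}, $|u-u_p|\le Cd$. Shrink the domain to $2C_0d\le\rho\le9$ and drop one turn at each end. Interior estimates for $u-u_p$ and \eqref{e:gauss} then give
\begin{equation}\label{e:gbound}
|g|\le C\,(\rho+d/\rho)\,,\qquad|\nabla g|\le C\,(1+d/\rho^2)\,.
\end{equation}
They also give $|g|\le1/20$ if $C_0$ is large, so that $|d\beta|\le|dz|/300$. Integrate this outward, starting from \eqref{e:core}. We get a constant $C_1$ so that $|\beta|\le\rho/100$ for $\rho\ge\rho_1/2$, where $\rho_1=C_1d$.

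Since $\alpha=z+\bar\beta$, the holomorphic function $\sigma=\log\alpha$ is there $C^1$ close to $\log\rho+i\theta$. It is therefore a coordinate on a part of the multi-valued graph that corresponds to the rectangle
\[
\cR=\{\,\log\rho_1\le\re\sigma\le2,\ \ -2\pi(k_1+2)\le\im\sigma\le2\pi(N+k_1+2)\,\}\,.
\]
From now on $\rho$ denotes $|\alpha|$, which is comparable to $|z|$.

\section{Variation from sheet to sheet}

The \emph{variation} of a finite sequence $(a_k)$ of complex numbers will mean the seminorm
\[
\sup\Big(\sum_j|a_{l_{j+1}}-a_{l_j}|^{4/3}\Big)^{3/4}\,,
\]
where the supremum is over increasing sequences of indices $l_j$. For a function $f$ on $\cR$ and $|\im\sigma|\le3\pi$, let $[f](\sigma)$ be the variation of $f(\sigma+2\pi ik)$, $-k_1\le k\le N+k_1$. Let $[f]_0(\sigma)$ be its variation over $0\le k\le N$; this is defined for $|\im\sigma|\le2\pi k_1$. Let $H_m$ be a primitive of $\alpha^m\,dh$ on $\Sigma_n$, with $H_0=h$.

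\begin{Lem}\label{l:var}
For $\sigma\in\cR$ with $|\im\sigma|\le3\pi$ we have $[g](\sigma)\le Cd/\rho$. Moreover,
\begin{equation}\label{e:moments}
[H_0]_0(0)\le Cd\log\log(1/d)\qquad\text{and}\qquad[H_m]_0(0)\le Cd/m\quad\text{for }m\ge1\,.
\end{equation}
\end{Lem}

\begin{proof}
For $k<l$, write $\Delta f=f(\sigma+2\pi il)-f(\sigma+2\pi ik)$ and $w(\rho)=u(\rho,2\pi l)-u(\rho,2\pi k)$. By monotonicity, the sum of the $w(\rho)$ over the consecutive pairs of any increasing sequence of indices is at most $Cd$. By the Harnack inequality, near the points in question the two sheets are at most $Cw$ apart, and their gradients differ by at most $Cw/\rho$. The two points have the same $\alpha$, so their $z$ coordinates differ by $|\Delta\beta|\le\rho/40$.

We begin at $\sigma_1=\log\rho_1$. Let $x$ and $x'$ be the points $\sigma_1+2\pi ik$ and $\sigma_1+2\pi il$, and let $x''$ be the point over $x$ on the sheet of $x'$. Since the curvatures blow up at $0$, Proposition \ref{p:holder} applies to $x$ and $x''$ with $r=Cd$. Using $|d\beta|\le|dz|/300$ between $x''$ and $x'$, we get
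\[
|\Delta\beta|\le Cd^{1/4}w^{3/4}+|\Delta\beta|/300\,.
\]
Hence $|\Delta\beta|\le Cd^{1/4}w^{3/4}$, and $x''$ is joined to $x'$ by a path of at most this length, up to a constant. By \eqref{e:holder2}, $|\Delta H_m|\le C\,2^{-m}d^{1/4}w^{3/4}$ for $d$ small. Raising to the power $4/3$ and summing gives
\begin{equation}\label{e:inner}
[\beta](\sigma_1)\le Cd\,,\qquad[H_m](\sigma_1)\le C\,2^{-m}d\,.
\end{equation}

At a general $\sigma$, \eqref{e:null}, \eqref{e:gbound} and $\partial_\sigma\beta=e^\sigma g^2$ give
\[
|\Delta g|\le\frac{Cw}{\rho}+C\Big(1+\frac d{\rho^2}\Big)|\Delta\beta|\,,\quad\
|\re\Delta h|\le Cw+C|\Delta\beta|\,,\quad\
|\Delta\partial_\sigma\beta|\le C(\rho^2+d)\,|\Delta g|\,.
\]
By Minkowski's inequality the same bounds hold for the variations, with $d$ in place of $w$. In particular,
\[
[\partial_\sigma\beta]\le C\,(d\rho+d^2/\rho)+C\,(\rho^2+d+d^2/\rho^2)\,[\beta]\,.
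\]
Integrate from $\sigma_1$ to $\sigma$, first horizontally and then vertically. The first term has integral at most $Cd$, and the coefficient of $[\beta]$ has integral at most $C$. Gronwall's inequality and \eqref{e:inner} give $[\beta]\le Cd$. Therefore
\begin{equation}\label{e:gvar}
[g]\le Cd/\rho\qquad\text{and}\qquad[\re h]\le Cd\,.
\end{equation}

Since $\partial_\sigma H_m=e^{(m+1)\sigma}g$, for $m\ge1$ we get
\[
[H_m]_0(0)\le C\,2^{-m}d+Cd\int_{\rho_1}^1\rho^{m-1}\,d\rho\le Cd/m\,.
\]
For $m=0$, this argument gives $[\partial_\sigma h]_0\le Cd$, which we must improve. Shifting the index $k$ in \eqref{e:gvar} shows that $[\re h]_0\le Cd$ for all $\sigma\in\cR$ with $|\im\sigma|\le2\pi k_1$. For real $\sigma\in(\sigma_1,0]$, set $t=\min\{\sigma-\sigma_1,\,2-\sigma\}$. The formula
\[
\partial_\sigma h(\sigma)=\frac1{\pi t}\int_0^{2\pi}\re h(\sigma+te^{i\phi})\,e^{-i\phi}\,d\phi
\]
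and its translates by $2\pi ik$ give $[\partial_\sigma h]_0\le Cd/t$. Together with \eqref{e:inner}, this yields
\[
[h]_0(0)\le Cd+Cd\int_{\sigma_1}^0\frac{d\sigma}{1+t}\le Cd\log\log(1/d)\,.\qedhere
\]
\end{proof}

\section{The contour integral}

We will use Young's inequality \cite{Y} in the following form. There is a constant $C$, independent of $N$, so that if the sequences $(a_k)$ and $(b_k)$ have variations $V_a$ and $V_b$, then
\begin{equation}\label{e:young}
\Big|\sum_{k=0}^{N-1}a_k\,(b_{k+1}-b_k)\Big|\le C\,(|a_0|+V_a)\,V_b\,.
\end{equation}
This holds because the exponent $4/3$ is less than $2$.

\begin{proof}
(of Proposition \ref{p:beta}). Let $\alpha_p$ and $g_p$ be the functions $\alpha$ and $g$ of $\cL_p$, with $\alpha_p(0)=0$. Since $\cL_p$ has small gradient, $\alpha_p$ is a holomorphic coordinate on it whose image contains $D_{\epsilon_2R/2}$. Thus $g_p=P(\alpha_p)$, where $P$ is holomorphic on this disk, $P(0)=0$ and $|P'|\le C$. By \eqref{e:core}, if $R$ is large, then
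\[
\varpi=d\beta-2P(\alpha)\,dh+P(\alpha)^2\,d\alpha
\]
is a bounded holomorphic one-form on $\Sigma_n\cap B_3$. It is exact, since each component is a disk. On sheets oriented as in \eqref{e:gauss},
\[
\varpi=G^2\,d\alpha\,,\qquad\text{where }G=g-P(\alpha)\,.
\]
We integrate $\varpi$ from $0$ to $q_n$ along two paths.

The first path is given by Lemma \ref{l:ca} and has length at most $Cd$. On it $|P(\alpha)|\le Cd$, so
\begin{equation}\label{e:short}
\Big|\int_0^{q_n}\varpi-\beta(q_n)\Big|\le Cd^2\,.
\end{equation}

For the second path, fix a positive $r\ll d^2$. The path has five pieces. The middle piece is the spiral $\re\sigma=0$ from $\sigma=0$ to $\sigma=2\pi iN$. Its initial point is joined to a point within $2r$ of $p$ by the lift of a segment to the sheet converging to $\cL_p$. Its final point is joined to a point within $2r$ of $q$ by the lift of a segment to the sheet converging to $\cL_q$. By Lemma \ref{l:ca}, these two points are joined to $0$ and $q_n$ by paths of length at most $Cr$, which contribute at most $Cr$.

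On the first lifted segment, $g\to g_p(z)$ and $d\alpha\to d\alpha_p$. By \eqref{e:core}, with $r$ arbitrarily small, $\alpha\to\alpha_p(z)$. Thus $G\to0$ there. For the same reason $G\to0$ uniformly on $|\re\sigma|\le1$, $|\im\sigma|\le3\pi$.

On the second lifted segment, \eqref{e:leaves} gives $|g-g_p(z)|\le Cd$ and $|d\alpha-d\alpha_p|\le Cd\,|dz|$. At its inner end both $\alpha$ and $\alpha_p$ are $O(d)$. Hence $|\alpha-\alpha_p(z)|\le Cd$ and $|G|\le Cd$ along it, so it contributes at most $Cd^2$.

It remains to estimate the integral over the spiral. Set
\[
a_{m,k}=\frac1{2\pi}\int_0^{2\pi}G(i\theta+2\pi ik)\,e^{-im\theta}\,d\theta\,,\qquad b_{m,k}=H_m(2\pi ik)\,.
\]
For $m\ge0$, the form $\alpha^mP(\alpha)\,d\alpha$ has integral zero over the unit circle. Therefore $2\pi i\,a_{-1-m,k}=b_{m,k+1}-b_{m,k}$. By Parseval's identity, the integral of $G^2\,d\alpha$ over the $k$-th turn is
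\[
2\pi i\sum_{m=-\infty}^\infty a_{m,k}\,a_{-1-m,k}=2\sum_{m=0}^\infty a_{m,k}\,(b_{m,k+1}-b_{m,k})\,.
\]

Since $P(e^\sigma)$ is periodic, $[G]=[g]$. Lemma \ref{l:var} and the Cauchy estimate give $[G]+[\partial_\sigma G]\le Cd$ on the segment from $0$ to $2\pi i$. Also $|G|+|\partial_\sigma G|\to0$ on this segment. Integrating by parts when $m\ge1$, we see that $|a_{m,0}|$ and the variation of $(a_{m,k})_k$ are both at most $Cd/(m+1)$. Now sum over $k$ for each $m$, using \eqref{e:young} and \eqref{e:moments}. The integral over the spiral is at most
\[
Cd^2\log\log(1/d)+\sum_{m=1}^\infty\frac{Cd^2}{m(m+1)}\le Cd^2\log\log(1/d)\,.
\]
Comparing with \eqref{e:short} proves the proposition.
\end{proof}

\part{Disks with a prescribed blow-up set}

In this part $\xi=x+iy$ is a complex parameter. For $v\in\CC$, set
\[
T(v)=(-2\re v,\,-2\im v,\,1-|v|^2)\,,\qquad V(v)=(1-v^2,\,i(1+v^2),\,2v)\,.
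\]
The map $v\mapsto T(v)/|T(v)|$ is an inverse stereographic projection taking $0$ to $(0,0,1)$. For the bilinear dot product, $V\cdot V=0$ and
\begin{equation}\label{e:VT}
V(v)\cdot T(g)=-2\,(g-v)\,(1+v\bar g)\,.
\end{equation}

\section{A criterion for embeddedness}

The data for a disk will be two holomorphic functions: $F$ gives the pitch and $c$ gives the direction of the axis. They are defined near $\Omega=\{|y|\le y_+(x)\}$, where $y_+$ is positive and continuous on $\RR$, and $F$ is real on $\RR$. Set $\rho=|F|\,e^y$. We assume:
\begin{enumerate}
\item[(W1)] $\re F>0$ and $|F'|\le\epsilon\re F$ on $\Omega$, and $\rho=1$ where $y=y_+(x)$.
\item[(W2)] $|c'|\le\epsilon\,\rho^{-1/4}\re F$ on $\Omega$.
\item[(W3)] On $\RR$ we have $|c|\le\epsilon$, $F\le\epsilon^3$, and $F(x)\to0$ as $|x|\to\infty$.
\end{enumerate}
The axis is a curve $\gamma:\RR\to\RR^3$ with $\gamma'=F\,T(c)$.

\begin{Pro}\label{p:embed}
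There exist $\epsilon>0$ and $C$ so that the following holds. Assume (W1)--(W3) and let $0<r\le\epsilon$. Suppose that $\gamma$ lies in $B_{5r}$, meets $B_{r/2}$, and has points with $x_3>2r$ and with $x_3<-2r$. Then there is a disk $\Sigma$ in $B_r$ that contains $\gamma\cap B_r$, so that:
\begin{enumerate}
\item $|A|(\gamma(x))\ge1/(CF(x))$ whenever $\gamma(x)\in B_r$.
\item For each $X\in\Sigma$ there is an $x\in\RR$ with $\big(F(x)+|X-\gamma(x)|\big)\,|A|(X)\le C$.
\end{enumerate}
\end{Pro}

\begin{proof}
By (W1), $\rho$ is increasing in $y$, so $|F|e^{|y|}\le1$ on $\Omega$. Then (W2) gives $|c'|\le\epsilon e^{-|y|/2}$, and hence $|c|\le3\epsilon$ on $\Omega$. Fix $\xi\in\Omega$ with $y\ge0$. Write $f=\re F(\xi)$, $\rho=\rho(\xi)$, and $\tau=\xi-it$ for $0\le t\le2y$. Integrating (W1) gives
\begin{equation}\label{e:Fest}
|F(\tau)-F(\xi)|\le(e^{\epsilon t}-1)f\,,\qquad e^{-\epsilon t}\le\frac{|F(\tau)|}{|F(\xi)|}\le e^{\epsilon t}\,,\qquad|F(\xi)|\le e^{\epsilon y}f\,.
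\end{equation}
The last inequality uses that $F(x)$ is real. By (W2), $|c'(\tau)|\le\epsilon\rho^{-1/4}fe^{t/3}$, so
\begin{equation}\label{e:cest}
|c(\tau)-c(\xi)|\le3\epsilon\,\rho^{-1/4}f\,e^{t/3}\,.
\end{equation}

\emph{The surfaces.} Set $c^*(\xi)=\overline{c(\bar\xi)}$. The axis extends holomorphically to $\Omega$ by $\gamma'=F\,(-c-c^*,\ i(c-c^*),\ 1-cc^*)$. For $\phi\in\RR$ define
\[
X_\phi(\xi)=\re\gamma(\xi)+\tfrac12\re\big(e^{i\phi}Z(\xi)\big)\,,\qquad Z(\xi)=\int_{\bar\xi}^{\xi}F(\tau)\,e^{-i\tau}\,V(c(\tau))\,d\tau\,.
\]
Then $X_\phi(x)=\gamma(x)$ and $X_0(\bar\xi)=X_\pi(\xi)$, so it is enough to work where $y\ge0$. Put
\[
\zeta=e^{i(\xi-\phi)}\,,\qquad g=\frac{c+\zeta}{1-c^*\zeta}\,.
\]
Differentiating, and comparing powers of $\zeta$, gives
\[
2\,\partial_\xi X_\phi=\gamma'+\frac F2\Big(\zeta^{-1}V(c)-\zeta\,\overline{V(c(\bar\xi))}\Big)=\frac F{2\zeta}\,(1-c^*\zeta)^2\,V(g)\,.
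\]
This is a nonzero holomorphic null vector. Hence $X_\phi$ is a conformal minimal immersion with normal direction $T(g)$. For $y\ge0$ its conformal factor is comparable to $\rho$, so $|A|$ is comparable to $|g'|/\rho$. We have $g'=i\zeta+O(\epsilon)$. Thus
\begin{equation}\label{e:curv}
|A|\le C/\rho\quad\text{for }y\ge0\,,\qquad|A|\ge1/(CF)\quad\text{for }y=0\,.
\end{equation}

\emph{Their position.} We can write
\begin{equation}\label{e:Z}
e^{i\phi}Z(\xi)=i\zeta^{-1}\int_0^{2y}e^{-t}F(\tau)\,V(c(\tau))\,dt\,.
\end{equation}
By \eqref{e:Fest} this equals $i\zeta^{-1}F(\xi)\,(1-e^{-2y})\,(1,i,0)+O(\epsilon\rho)$. Also
\[
|\re\gamma(\xi)-\gamma(x)|\le Cy\,e^{\epsilon y}|F(\xi)|\le C\rho\,e^{-y/2}\,.
\]
Finally, \eqref{e:Fest} gives $F(x)\le\rho\,e^{-(1-\epsilon)y}$ and $\rho\,e^{-y/2}\le F(x)\,e^{(1/2+\epsilon)y}$. Since $\rho\le1$, these imply $\rho\,e^{-y/2}\le F(x)^{1/3}$. We conclude that $F(x)+|X_\phi(\xi)-\gamma(x)|\le C\rho$ and that
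\begin{equation}\label{e:pos}
X_\phi(\xi)=\gamma(x)+\tfrac12\rho\,\mathbf e+O\big(\epsilon\rho+F(x)^{1/3}\big)\,,
\end{equation}
where $\mathbf e$ is a horizontal unit vector.

\emph{Changing the phase is transverse.} By \eqref{e:VT} and \eqref{e:Z}, with $g=g(\xi)$,
\[
\partial_\phi X_\phi\cdot T(g)=\re\int_0^{2y}e^{-t}F(\tau)\,Q(\tau)\,dt\,,\qquad Q(\tau)=\zeta^{-1}\,(g-c(\tau))\,(1+c(\tau)\bar g)\,.
\]
Here $Q(\xi)=(1+cc^*)(1+c\bar g)/(1-c^*\zeta)$ and $g=c+O(e^{-y})$. Setting $Q_0=(1+|c(\xi)|^2)^2$, it follows that
\[
|Q(\tau)-Q_0|\le Ce^y\,|c(\tau)-c(\xi)|+C\,|c(\bar\xi)-c(\xi)|+C\epsilon\,e^{-y}\,.
\]
Multiply by $|F(\xi)|=\rho\,e^{-y}$. By \eqref{e:cest}, the first two terms become at most $C\epsilon\rho^{3/4}fe^{t/3}$ and $C\epsilon\rho^{3/4}f$. By \eqref{e:Fest}, the third becomes at most $C\epsilon f$. Using \eqref{e:Fest} again,
\[
|F(\tau)\,Q(\tau)-F(\xi)\,Q_0|\le C\epsilon f\,e^{t/2}\,.
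\]
Since $Q_0\ge1$ is real, for $\epsilon$ small and $y>0$ we get
\begin{equation}\label{e:jacobi}
\partial_\phi X_\phi\cdot T(g)\ge f\int_0^{2y}\big(e^{-t}-C\epsilon\,e^{-t/2}\big)\,dt\ge\tfrac12f\,(1-e^{-2y})>0\,.
\end{equation}

\emph{Embeddedness.} On the solid tube $\{(x,\omega)\in\RR\times\CC\mid|\omega|\le y_+(x)\}$, define
\[
\cX(x,ye^{i\phi})=X_\phi(x+iy)\,.
\]
Both $\re\gamma(\xi)$ and $Z(\xi)/y$ are real analytic and even in $y$, so $\cX$ is smooth. For real $\omega$ of either sign, $\cX(x,\omega)=X_0(x+i\omega)$. By \eqref{e:jacobi}, $\cX$ is a local diffeomorphism where $\omega\ne0$. The same holds at $\omega=0$. There $\partial_x\cX=F\,T(c)$, while the derivative in $\omega$ is $\omega\mapsto\re(i\omega Fe^{-ix}V(c))$, which maps onto $T(c)^\perp$.

Suppose that $X_\phi(\xi)\in\overline{B}_{3r/2}$. By \eqref{e:pos}, $\rho\le C\,(r+F(x)^{1/3})\le C\epsilon<1$, and
\[
|x_3(\gamma(x))|\le3r/2+C\epsilon r+CF(x)^{1/3}\,.
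\]
Since $x_3\circ\gamma$ is increasing and passes both $-2r$ and $2r$, this bounds $|x|$. Thus $\cX^{-1}(\overline B_{3r/2})$ is a compact subset of the interior of the tube. Each component of $\cX^{-1}(B_{3r/2})$ is therefore a covering of $B_{3r/2}$, and so is mapped diffeomorphically.

The curve $\gamma$ is nearly vertical and meets $B_{r/2}$, so $\gamma^{-1}(B_r)$ is an interval. Let $W$ be the component of $X_0^{-1}(B_r)$ containing this interval. It is simply connected by the maximum principle, and $X_0:W\to B_r$ is a proper embedding. Set $\Sigma=X_0(W)$. Properties (1) and (2) follow from \eqref{e:curv} and the bound stated before \eqref{e:pos}.
\end{proof}

Fix this $\epsilon$ for the rest of the paper.

\section{The building block}

For small $d>0$, set
\[
L=\log(1/d)\,,\qquad\ell=\sqrt L\,,\qquad a=L+\ell\,,\qquad\Omega_d=\{|y|\le L+3\log(L+|x|)\}\,.
\]
The pitch of a block will be a multiple of the Poisson kernel
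\[
E(\xi)=\frac1\pi\,\frac a{a^2+\xi^2}=\frac1{2\pi}\Big(\frac1{a+i\xi}+\frac1{a-i\xi}\Big)\,.
\]
Its poles $\pm ia$ lie just outside $\Omega_d$. We will add to $c$ an oscillation with frequencies between about $1/L$ and $1/\ell$. Each dyadic range of these frequencies moves the axis sideways by about $d^2$, and there are about $\log L$ ranges.

\begin{Lem}\label{l:block}
There exists $\eta\in(0,\epsilon^3)$ so that the following holds. Let $p,q\in\RR^3$ with $0<d=|p-q|\le\eta$, and suppose that $q-p$ is a positive multiple of $T(c^\sharp)$. Let $c_\pm\in\CC$ satisfy
\[
|c_-|\le\eta\,,\qquad|c_+-c_-|\le\eta\,d\,,\qquad|c^\sharp-c_-|\le\eta\,d\log L\,.
\]
Then there are $\lambda\in[d/2,2d]$ and an entire function $c$ so that, with $F=\lambda E$:
\begin{enumerate}
\item On $\RR$ we have $|c-c_-|\le d^{3/4}$, $c(\pm\infty)=c_\pm$, and $\int_\RR F\,T(c)\,dx=q-p$.
\item On $\Omega_d$ we have $\re F>0$, $|F'|\le\epsilon\re F$, $|F|\le d/2$, and $F\to0$ as $|x|\to\infty$. On $\partial\Omega_d$ we have $e^{|y|}\re F>1$.
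\item On $\Omega_d$ we have $|c'|\le\epsilon\,\Theta\re F$. Here $\Theta=e^{(L-y)_+/4}$ if $|x|\le1/d$, and $\Theta=1$ otherwise.
\end{enumerate}
\end{Lem}

\begin{proof}
We take $\eta$ small, so that $L$ is large. If $\xi\in\Omega_d$ and $|x|\le L^2$, then $|y|\le L+7\log L$, so $a\pm y\ge\ell/2$. In the formula
\begin{equation}\label{e:reE}
2\pi\re E=\frac{a-y}{(a-y)^2+x^2}+\frac{a+y}{(a+y)^2+x^2}
\end{equation}
both terms are then positive. It follows that $|E'|\le(2/\ell)\re E$ and $|E|\le1/\ell$. If instead $|x|\ge L^2$, then $|y|\le L+4\log|x|$ and $a+|y|\le C|x|^{1/2}$. Hence $E=(1+O(1/L))\,a/(\pi x^2)$ and $|E'|\le C|E|/|x|$. In both cases $\re E\ge L/(C(L^2+x^2))$. These bounds give (2) for every $\lambda\in[d/2,2d]$.

Fix a smooth even function $\chi$ supported in $[-1,1]$, equal to $1$ on $[-1/2,1/2]$, and nonincreasing on $[0,1]$. For $s>0$ set
\[
k_s(\xi)=\frac1{2\pi}\int_\RR\chi(s\tau)\,e^{i\tau\xi}\,d\tau\,.
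\]
This function is entire and even, has integral one on $\RR$, and satisfies
\[
|k_s(\xi)|\le Cs^{-1}e^{|y|/s}\,(1+|\xi|/s)^{-8}\,.
\]
We claim that on $\Omega_d$
\begin{equation}\label{e:kernels}
|k_L(\xi)|+|k_L(\xi-ia)|+|k_\ell(\xi-ia)|\le C\,\Theta\re E\,.
\end{equation}
If $|x|\le L^2$, the first two terms are at most $CL/(L^2+x^2)$. The third is at most $Ce^{(a-y)/\ell}\,\ell/((a-y)^2+x^2)$, and so by \eqref{e:reE} at most $Ce^{(L-y)_+/\ell}\re E$. If $|x|\ge L^2$, then $s^7|x|^{-8}\le|x|^{-9/2}$ for $s\le L$, and $|y-a|\le(L-y)_++\ell+4\log|x|$. Hence the first two terms are at most $C|x|^{-4}$, and the third is at most $Ce^{(L-y)_+/\ell}|x|^{-4}$. If moreover $|x|\ge1/d$, then $(L-y)_+\le6\log|x|$, so $e^{(L-y)_+/\ell}\le|x|$. This proves \eqref{e:kernels}.

For $b\in\CC$ define
\[
c(\xi)=c_-+(c_+-c_-)\int_{-\infty}^{\xi}k_L+b\,\kappa(\xi)\,,\qquad
\kappa(\xi)=\frac1{2\pi i}\int_\RR\frac{\chi(\ell\tau)-\chi(L\tau)}{\tau}\,e^{i\tau(\xi-ia)}\,d\tau\,.
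\]
Then $\kappa'=k_\ell(\xi-ia)-k_L(\xi-ia)$. The function $\chi(\ell\tau)-\chi(L\tau)$ is nonnegative and supported in $1/(2L)\le|\tau|\le1/\ell$, and
\[
\int_0^\infty\frac{\chi(\ell\tau)-\chi(L\tau)}{\tau}\,d\tau=\log(L/\ell)=\tfrac12\log L\,.
\]
Thus on $\RR$ we have $\kappa(\pm\infty)=0$ and $|\kappa|\le e^{a/\ell}\log L\le d^{-1/4}$. Since $\int_\RR E\,e^{i\tau x}\,dx=e^{-a|\tau|}$,
\begin{equation}\label{e:gain}
\Big|\int_\RR E\,\kappa\,dx\Big|=\frac1{2\pi}\int_0^\infty\frac{\chi(\ell\tau)-\chi(L\tau)}{\tau}\,(1-e^{-2a\tau})\,d\tau\ge\frac{\log L}{20}\,.
\end{equation}

It remains to choose $b$ and $\lambda$. Since $E$ and $k_L$ are even, the mean of $c$ is
\[
v:=\int_\RR E\,c\,dx=\frac{c_++c_-}2+b\int_\RR E\,\kappa\,dx\,.
\]
We use $v$ as the parameter in place of $b$, and let it range over the disk $|v-c^\sharp|\le d^{4/3}$. By \eqref{e:gain}, $|b|\le C\eta^{1/3}d$ on this disk. For $\eta$ small, \eqref{e:kernels} now gives (3), and $|c-c_-|\le d^{3/4}$ on $\RR$. Hence $\vartheta(v):=\int_\RR E\,|c-v|^2\,dx\le Cd^{3/2}$, and
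\[
\int_\RR E\,T(c)\,dx=\big(-2\re v,\ -2\im v,\ 1-|v|^2-\vartheta(v)\big)\,.
\]
This vector is a positive multiple of $T(c^\sharp)$ when $v$ is a fixed point of the continuous map
\[
v\mapsto c^\sharp\,\frac{1-|v|^2-\vartheta(v)}{1-|c^\sharp|^2}\,.
\]
Since $|c^\sharp|\le2\eta$, this map takes the disk into itself, and Brouwer's theorem gives a fixed point. The vector then has length close to one, so a suitable $\lambda\in[d/2,2d]$ gives (1).
\end{proof}

\section{Stacking the blocks and Theorem \ref{t:suf}}

We will use that for $\Lambda\ge1$ and $t\ge0$
\begin{equation}\label{e:ll}
\LL(\Lambda t)\le\big(1+\log(1+\log\Lambda)\big)\LL(t)\,.
\end{equation}

\begin{proof}
(of Theorem \ref{t:suf}). Scale so that $R$ is a large absolute constant, and let $r$ be a small absolute constant. Rotate so that $\nu(0)=(0,0,1)$. On $K'=K\cap\overline B_r$, choose the sign of $\nu$ so that it points up, and write $\nu(p)$ as a positive multiple of $T(c_p)$. By \eqref{e:adm1}, \eqref{e:adm2} and \eqref{e:ll}, the chords of $K'$ are nearly vertical, so $K'$ is ordered by height. Moreover, for $R$ large and $r$ small, the hypotheses of Lemma \ref{l:block} hold for all $p,q\in K'$ with $q$ above $p$, taking $c_-=c_p$ and $c_+=c_q$.

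Let $p_{\rm top}$ and $p_{\rm bot}$ be the highest and lowest points of $K'$. Add two more points,
\[
p^+=p_{\rm top}+3r\,\nu(p_{\rm top})\,,\qquad p^-=p_{\rm bot}-3r\,\nu(p_{\rm bot})\,,
\]
with the same $\nu$ as $p_{\rm top}$ and $p_{\rm bot}$, respectively. Choose increasing finite subsets of $K'$ that contain $0$, $p_{\rm top}$ and $p_{\rm bot}$ and have dense union. List the $n$-th subset together with $p^\pm$, in order of height, as $p_0,\dots,p_J$. Let $(F_j,c_j)$ be the block from $p_{j-1}$ to $p_j$ given by Lemma \ref{l:block}. Denote its parameters by $d_j$, $L_j$ and $\Theta_j$, and its axis by $\gamma_j(x)=p_{j-1}+\int_{-\infty}^xF_j\,T(c_j)$.

For a large number $S$ depending on $n$, set
\[
F(\xi)=\sum_{j=1}^JF_j(\xi-jS)\,,\qquad c(\xi)=c_{p_0}+\sum_{j=1}^J\big(c_j(\xi-jS)-c_{p_{j-1}}\big)\,,
\]
and $\gamma(x)=p_0+\int_{-\infty}^xF\,T(c)$. Let $I_j=[(j-\frac12)S,(j+\frac12)S]$, with $I_1$ and $I_J$ extended to $-\infty$ and $+\infty$. As $S\to\infty$, the differences between $F$, $c$, $\gamma$ and the translates of $F_j$, $c_j$, $\gamma_j$ go to zero uniformly on $I_j$. In particular, (W3) holds for $S$ large.

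On the intersection of the domains $\Omega_{d_j}+jS$, we have $\re F>0$ and $|F'|\le\epsilon\re F$ by addition. On its boundary, $e^{|y|}\re F>1$. Since $\partial_y\log\rho\ge1-\epsilon$, the equation $\rho=1$ defines a continuous function $y_+>0$ inside this intersection. This gives $\Omega$ and (W1).

We check next that $\Theta_j(\xi-jS)\le\rho^{-1/4}$ on $\Omega$. This is clear if $|x-jS|>1/d_j$, since $\rho\le1$. If $|x-jS|\le1/d_j$, then $|F|\le d_j$ for $S$ large, so $\rho\le e^{-(L_j-y)_+}$, as required. Adding the inequalities in Lemma \ref{l:block}(3) now gives (W2).

For $S$ large, $\gamma$ is nearly vertical, starts at $p^-$, and passes close to $0$ and $p^+$. Thus Proposition \ref{p:embed} gives a disk $\Sigma_n$ in $B_r$. We also take $S$ so large that the differences above are at most $1/n$, and so that for $0<j<J$
\[
F\big((j+\tfrac12)S\big)+\big|\gamma\big((j+\tfrac12)S\big)-p_j\big|\le1/n\,.
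\]
By Proposition \ref{p:embed}(1), the curvatures of the $\Sigma_n$ blow up at every point of $K\cap B_r$.

Conversely, suppose that along a subsequence $X_n\in\Sigma_n$ converge to $X\in B_r$ and $|A|(X_n)\to\infty$. Proposition \ref{p:embed}(2) gives $j=j_n$ and $t_n\in I_j-jS$ with $F_j(t_n)\to0$ and $\gamma_j(t_n)\to X$. If $d_j\to0$ along a subsequence, then $|\gamma_j(t_n)-p_j|\le Cd_j\to0$. Otherwise $d_j$ is bounded below, and $F_j(t_n)\to0$ forces $|t_n|\to\infty$. Then the distance from $\gamma_j(t_n)$ to $\{p_{j-1},p_j\}$ goes to zero. In both cases $X\in K'\cup\{p^\pm\}$, and so $X\in K$. Therefore $K\cap B_r$ is the blow-up set. Since $r/R$ is an absolute constant, the theorem follows.
\end{proof}

\begin{proof}
(of Corollary \ref{c:main}). By \eqref{e:ll}, an $(M,R)$-admissible set is $(1,R')$-admissible for all small $R'$. Hence (1) follows from Theorems \ref{t:nec} and \ref{t:suf}. Taking $\nu$ to be the unit tangent of the curve gives (4).

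For (2), rotate so that $\nu(p)$ is vertical. Near $p$, the set $K$ is the graph $z=\psi(x_3)$ of a function on a closed subset of $\RR$. Let $\psi_1$ be the slope of $\nu$, and set $\omega(t)=t\log\log(1/t)$, which is increasing and concave for small $t$. Admissibility says that $\psi_1$ is Lipschitz and that
\[
|\psi(t')-\psi(t)-\psi_1(t)\,(t'-t)|\le M'\,|t'-t|\,\omega(|t'-t|)
\]
for some $M'$. Whitney's extension theorem, in the form of \cite{G}, extends $\psi$ to a $C^1$ function whose derivative has modulus $O(\omega)$.

For (3), the set \eqref{e:example} is admissible with $\nu\equiv(0,0,1)$. Indeed, if the higher of two of its points has height $t$, then they are at least $t/2$ apart, and their horizontal distance is at most $t\,\omega(t)$. By (1) it is a blow-up set near $0$. A regular $C^1$ curve containing it near $0$ has vertical tangent at $0$. If the unit tangent had modulus $o(\omega)$, then the curve would satisfy $|z|=o(|x_3|\,\omega(|x_3|))$ near $0$. This fails at the points of \eqref{e:example}.
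\end{proof}

\end{document}
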